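\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[bookmarks=false]{hyperref}
\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem{example}[theo]{Example}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\F}{\mathbf F}
\newcommand{\bM}{\mathbf M}
\newcommand{\bB}{\mathbf B}
\newcommand{\ba}{\mathbf a}
\newcommand{\rL}{\mathrm L}
\newcommand{\core}{\mathrm c}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
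\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\QN}{\mathcal{QN}}
\newcommand{\ovt}{\mathbin{\overline\otimes}}

\begin{document}

\title[Quasi-normalizers in amalgamated free products]{Quasi-normalizers of amenable subalgebras in amalgamated free product von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nonamenable free product of von Neumann algebras, taken with respect to arbitrary faithful normal states, has no diffuse amenable quasi-regular subalgebra with expectation. This strengthens the theorem of Boutonnet, Houdayer and Raum on the absence of Cartan subalgebras. It follows from a trichotomy for quasi-normalizers in arbitrary amalgamated free products $M_1\ast_BM_2$, which extends the theorems of Ioana, Vaes and Isono on normalizers. We also prove a Peterson--Thom theorem for type I subalgebras of tracial amalgamated free products, and show that in this generality it fails for amenable subalgebras. The proofs use neither weak amenability nor matrix models. They rest on a Cotlar identity in a noncommutative compactification of the Bass--Serre tree.
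\end{abstract}

\maketitle

\section{Introduction and main results}

A von Neumann subalgebra $A$ of a tracial von Neumann algebra $M$ is \emph{quasi-regular} \cite{Po01} if $M$ is generated by its \emph{quasi-normalizer}, that is, by the elements $x$ for which there are $x_1,\dots,x_n\in M$ with
$$Ax\subset\sum_jx_jA\quad\text{and}\quad xA\subset\sum_jAx_j.$$
Definition \ref{def:QN} gives the version that we use for algebras of arbitrary type. Cartan subalgebras, and more generally regular subalgebras, are quasi-regular. Commensurated subgroups and symmetric enveloping inclusions of subfactors provide quasi-regular subalgebras that need not be regular.

Two methods are available to show that a free product has no large amenable subalgebra. The first is free entropy. Voiculescu \cite{Vo95} used it to exclude Cartan subalgebras from the free group factors, and Jung \cite{Ju05} treated free products of diffuse Connes embeddable tracial algebras. Hayes \cite{Ha15} showed that these algebras have no diffuse amenable quasi-regular subalgebra either. The solution of the Peterson--Thom conjecture \cite{PT11,Ha20,BC22,BC23} implies moreover that the quasi-normalizer of a diffuse amenable subalgebra of $\rL(\F_n)$ generates an amenable algebra \cite{HJK23}. See \cite{HJKN24} for free Araki--Woods factors. All these arguments need matrix models, which do not always exist \cite{JNVWY}.

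The second method is Popa's deformation/rigidity theory. Building on \cite{OP07,PV11}, Ioana \cite{Io12} and Vaes \cite{Va13} described the normalizers of relatively amenable subalgebras in tracial amalgamated free product (AFP) von Neumann algebras. Boutonnet, Houdayer and Raum \cite{BHR12} proved that no nonamenable free product, of any type, has a Cartan subalgebra. After further work in \cite{HU15,BHV15}, Isono \cite[Theorem F in the source file]{Is19} described the stable normalizer of $A\subset e(M_1\ast_BM_2)e$ for arbitrary $B$, assuming that $A$ is amenable relative to $B$ and contains its relative commutant. These results need no matrix models. They rely on weak compactness, a property of the action of the normalizer, and they do not cover general quasi-normalizers.

We give a third method, which controls quasi-normalizers in every amalgamated free product.

\subsection*{Statement of the main results}
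The algebras in the following statements have separable predual, and amalgamated free products are taken with respect to faithful normal conditional expectations. Our first result strengthens \cite[Theorem A]{BHR12}.

\begin{letterthm}\label{thmA}
Let $(M,\varphi)=(M_1,\varphi_1)\ast(M_2,\varphi_2)$ be any free product with respect to faithful normal states, with $\dim M_1\geq2$ and $\dim M_2\geq3$. Then no nonzero corner $eMe$ has a diffuse amenable quasi-regular von Neumann subalgebra with expectation.
\end{letterthm}

The expectation is needed. If $M$ is properly infinite, then $1\otimes\rL^\infty(\R)$ is regular in $M\ovt\bB(\rL^2(\R))\cong M$.

Theorem \ref{thmA} is a consequence of our main result, which has no assumption on $M_1$, $M_2$, $B$, the type of $A$ or its relative commutant.

\begin{letterthm}\label{thmB}
Let $M=M_1\ast_BM_2$ be any amalgamated free product. Let $A\subset1_AM1_A$ be a von Neumann subalgebra with expectation which is amenable relative to $M_1$ or to $M_2$ inside $M$. Put $P=\QN_M(A)''$. Then at least one of the following holds.
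\begin{enumerate}
\item $A\preceq_MB$.
\item $P\preceq_MM_i$ for some $i\in\{1,2\}$.
\item $P$ is amenable relative to $B$ inside $M$.
\end{enumerate}
\end{letterthm}

This extends the trichotomies of Vaes and Isono to quasi-normalizers, and it removes Isono's assumption on the relative commutant. To our knowledge the statement is new already for tracial free products and for tracial crossed products $B\rtimes\F_2$.

For amenable $B$, the hypotheses of \cite[Theorem B]{BHR12} can be replaced by two nondegeneracy conditions. An inclusion $N\subset M$ has a \emph{trivial corner} \cite{HV12} if $fMf=Nf$ for some nonzero projection $f\in N'\cap M$.

\begin{letterthm}\label{thmC}
Let $M=M_1\ast_BM_2$ with $B$ amenable. Assume that $M$ has no amenable direct summand and that neither $M_1\subset M$ nor $M_2\subset M$ has a trivial corner. Then every amenable quasi-regular von Neumann subalgebra $A\subset M$ with expectation satisfies $A\preceq_MB$.
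\end{letterthm}

Neither condition can be omitted, as one sees from $M=\C^2\ast\C^2$ and from the case $M_2=B$. When $A$ is a Cartan subalgebra, Theorem \ref{thmC} can also be deduced from Isono's theorem.

The Peterson--Thom theorem says that two amenable subalgebras of $\rL(\F_n)$ with diffuse intersection generate an amenable algebra. Our last result is a version for type I subalgebras that holds in all tracial AFP algebras.

\begin{letterthm}\label{thmD}
Let $M=M_1\ast_BM_2$ be tracial. Let $A_1,A_2,\dots$ be a finite or infinite sequence of at least two unital type ${\rm I}$ von Neumann subalgebras such that $A_n\cap A_{n+1}\npreceq_MB$ for all $n$. Let $P$ be the von Neumann algebra generated by their normalizers. Then $P\preceq_MM_i$ for some $i$, or $P$ is amenable relative to $B$ inside $M$.
\end{letterthm}

In particular, a nonamenable tracial free product is never generated by a sequence of Haar unitaries in which consecutive terms commute. For Connes embeddable algebras this follows from free entropy theory.

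It is natural to ask whether ``type I'' can be replaced by ``amenable'' in Theorem \ref{thmD}. Example \ref{ex:SL2} shows that it cannot for general $B$, even for just one of two subalgebras. We do not settle this question in the case $B=\C$.

\subsection*{Comments on the proofs}
Let $\Lambda$ be a subgroup of $\Gamma_1\ast_\Sigma\Gamma_2$ with no finite orbit on the edges of the Bass--Serre tree. The $\Lambda$-invariant probability measures on the compactified tree are all carried by one set of at most two points. If this set is nonempty, its uniform measure is canonical, and the commensurator of $\Lambda$ preserves it. For equivalence relations, arguments of this kind go back to Adams \cite{Ad90}. We prove a version for von Neumann algebras.

The compactified tree is replaced by the von Neumann algebra $\cL$ generated by $M$ and a universal ``half-tree'' projection. Its C$^*$-algebraic counterpart was studied by Hasegawa \cite{Has16}. Invariant measures are replaced by central functionals, as in the work of Boutonnet--Carderi \cite{BC14} and Boutonnet--Houdayer \cite{BH16} on maximal amenability.

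The half-tree projection satisfies a form of the Cotlar identity of Mei and Ricard \cite{MR17}. Houdayer and Ioana \cite{HIo23} applied the resulting $\rL^p$-estimates to ultraproducts. We use the identity itself, and extend it to all of $\cL$ along sequences that tend to infinity relative to $B$. For a subalgebra $C\npreceq_MB$, this shows that the part of $C'\cap\cL$ seen by $C$-central functionals is a $\Z/2\Z$-graded extension of a summand of $C'\cap M$ (Theorem \ref{thm:ends}). This replaces the bound of two points and produces a canonical $C$-central functional. Comparing it with other central functionals gives a uniform lower bound on the whole quasi-normalizer (Theorem \ref{thm:semifinite}).

These arguments take place in semifinite algebras. The passage to type III uses continuous cores as in \cite{BHR12}, together with results of Isono \cite{Is19} and Marrakchi \cite{Ma23}.

\tableofcontents

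\section{Preliminaries}

Von Neumann algebras have separable predual, except for the universal algebra $\cL$ of Section \ref{sec:boundary} and its subalgebras. A subalgebra $A\subset1_AM1_A$ is \emph{with expectation} if it is the range of a faithful normal conditional expectation $E_A$. For a unital subalgebra $N\subset M$ with expectation, $\langle M,N\rangle=(JNJ)'$ is the basic construction and $e_N$ is the Jones projection. We write $\core(M)$ for the continuous core and $R_\infty$ for the amenable factor of type ${\rm III_1}$. Inner products are linear in the first variable.

\subsection{Intertwining techniques}
Popa's intertwining relation \cite{Po01,Po03} was extended to arbitrary types in \cite{HI15}. One writes $A\preceq_MN$ if there are projections $e\in A$ and $f\in N$, a unital normal $\ast$-homomorphism $\theta:eAe\to fNf$ whose range is with expectation, and a nonzero partial isometry $v\in eMf$ with $av=v\theta(a)$ for all $a\in eAe$. We use the following known criteria.

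\begin{theo}\label{thm:intertwining}
Let $A\subset1_AM1_A$ and $N\subset M$ be with expectation.
\begin{enumerate}
\item \cite[Theorem 2]{BH16} We have $A\preceq_MN$ if and only if there is a normal $A$-bimodular completely positive map $\Phi:\langle M,N\rangle\to A$ with $\Phi(1_A)\neq0$.
\item \cite[Theorem 4.3]{HI15} If $A$ is finite, then $A\npreceq_MN$ if and only if there is a net $a_k\in\cU(A)$ with $E_N(xa_ky)\to0$ strongly for all $x,y\in M$.
\item \cite[Theorem 2.1, Lemma 2.3]{BHR12} Let $\Tr=\Tr\circ E_N$ be a faithful normal semifinite trace on $M$ with $\Tr(1_A)<\infty$. Then $A\npreceq_MN$ if and only if there is a sequence $a_k\in\cU(A)$ with $\|E_N(xa_ky)\|_2\to0$ for all $x,y\in M$. Also, $A\preceq_MN$ if and only if there are a finite trace projection $e\in N$, a normal $\ast$-homomorphism $\theta:A\to\bM_n(eNe)$ and a nonzero $v\in\bM_{1,n}(1_AMe)$ with $av=v\theta(a)$ for all $a\in A$.
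\item \cite[Theorem A]{Is19} If $\core(A\ovt R_\infty)\preceq_{\core(M\ovt R_\infty)}\core(N\ovt R_\infty)$, the cores being embedded by means of $E_A\otimes\id$ and $E_N\otimes\id$, then $A\preceq_MN$.
\end{enumerate}
\end{theo}

\subsection{Quasi-normalizers}\label{sec:QN}

\begin{df}\label{def:QN}
Let $A\subset1_AM1_A$ be with expectation. A row $X=(x_1,x_2,\dots)$ over $1_AM1_A$ with $\sum_jx_jx_j^*$ bounded is \emph{$A$-intertwining} if there is a normal $\ast$-homomorphism $\theta:A\to A\ovt\bB(\ell^2)$ with $aX=X\theta(a)$ for all $a\in A$. The \emph{quasi-normalizer} $\QN_M(A)$ is the set of all $x$ such that both $x$ and $x^*$ are entries of $A$-intertwining rows. We call $A$ \emph{quasi-regular} in $1_AM1_A$ if $\QN_M(A)''=1_AM1_A$.
\end{df}

Intertwining rows can be concatenated, composed, and multiplied by scalar unitary matrices, so $\QN_M(A)$ is a $\ast$-algebra. It contains the normalizer of $A$. It also contains the stable normalizer $\{x:xAx^*\subset A,\ x^*Ax\subset A\}$. Indeed, if $v$ is a partial isometry in the latter, take partial isometries $w_j\in A$ with $w_1=vv^*$ and $w_j^*w_j\leq vv^*$ whose ranges add up to the central support of $vv^*$. Then the row $(w_jv)_j$ is $A$-intertwining.

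For tracial $M$ we recover the usual algebra $\QN_M(A)''$, whose $\rL^2$-space is spanned by the $A$-$A$-subbimodules of finite dimension on both sides.

The quasi-normalizer is invariant under every automorphism that preserves $A$. By Takesaki's theorem \cite[Theorem IX.4.2]{Ta03}, every $E_A$ therefore factors through a faithful normal conditional expectation onto $\QN_M(A)''$.

Now let $(\cM,\Tr)$ be semifinite, let $q\in\cM$ be a finite trace projection, and let $C,Q\subset q\cM q$ be unital subalgebras. We denote by $\cI(C,Q)$ the closed span of the $C$-$Q$-subbimodules of $\rL^2(q\cM q)$ that have finite dimension over $Q$. As usual \cite{Po03}, every nonzero subbimodule of $\cI(C,Q)$ contains the entries of a nonzero row $v\in\bM_{1,n}(\rL^2(q\cM q))$ such that $cv=v\theta(c)$ for all $c\in C$, for some normal $\ast$-homomorphism $\theta:C\to\bM_n(Q)$.

\subsection{Amalgamated free product von Neumann algebras}
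Let $(M,E)=(M_1,E_1)\ast_B(M_2,E_2)$ and $M_i^\circ=\ker E_i$. We refer to \cite{Ue98} for the construction. The $\ast$-algebra generated by $M_1$ and $M_2$ is
$$M_\alg=B\oplus\cW_{11}\oplus\cW_{12}\oplus\cW_{21}\oplus\cW_{22},$$
where $\cW_{ij}$ is spanned by the reduced words with first letter in $M_i^\circ$ and last letter in $M_j^\circ$. Let $h$ and $h'$ be the projections of $M_\alg$ onto $\cW_{11}\oplus\cW_{12}$ and $\cW_{11}\oplus\cW_{21}$. They commute and are $B$-bimodular, and
$$h'(x)=h(x^*)^*,\qquad E(y^*h(x))=E(h(y)^*x).$$
The map $h$ is right $M_2$-modular and $h+E$ is right $M_1$-modular. By induction on word length, for every $y\in M_\alg$ there are finitely many $u_j,v_j\in M_\alg$ such that
\begin{equation}\label{eq:commutator}
h(xy)-h(x)y=\sum_jE(xv_j)u_j\qquad\text{for all }x\in M_\alg.
\end{equation}

\begin{df}
In a unital $\ast$-representation of $M_\alg$, a \emph{ping-pong projection} is a projection $p$ commuting with $B$ such that $p_1=p$ and $p_2=1-p$ satisfy
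$$p_1M_2^\circ p_1=0=p_2M_1^\circ p_2.$$
\end{df}

A letter of $M_i^\circ$ maps the range of $1-p_i$ into the range of $p_i$. Hence $(1-p_i)\cW_{ij}(1-p_j)=0$. These four relations combine into the \emph{Cotlar identity} (compare \cite{MR17})
\begin{equation}\label{eq:cotlar}
pxp-h(x)p-ph'(x)+hh'(x)=E(x)p\qquad\text{for all }x\in M_\alg.
\end{equation}

Fix a faithful normal state $\varphi=\varphi\circ E$. Then $h$ extends to an orthogonal projection on $\rL^2(M,\varphi)$. Both $h+e_B\in\langle M,M_1\rangle$ and $h\in\langle M,M_2\rangle$ are ping-pong projections, and they commute with $\Delta_\varphi^{\mathrm it}$. Put $p=h+e_B$. The identification $\rL^2(M)\ominus\rL^2(M_1)=\rL^2(M_1)\otimes_Bp_2\rL^2(M)$ gives a normal $\ast$-homomorphism
\begin{equation}\label{eq:pi}
\pi:\langle M_1,B\rangle\to\langle M,M_1\rangle,\qquad\pi(e_B)=p_2,\quad\pi(x)=x(1-e_{M_1})\quad(x\in M_1);
\end{equation}
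see \cite[Section 3]{BH16}.

An AFP $\cM=\cM_1\ast_\cB\cM_2$ is \emph{semifinite} if it comes with a faithful normal semifinite trace $\Tr=\Tr\circ E$. The core $\core(M)=\core(M_1)\ast_{\core(B)}\core(M_2)$ is always of this form.

\subsection{Relative amenability and continuous cores}
Following \cite{OP07,Is19}, $A\subset1_AM1_A$ is \emph{amenable relative to} $N\subset M$ if there is a conditional expectation $1_A\langle M,N\rangle1_A\to A$ that is faithful and normal on $1_AM1_A$. This holds when $A$ is amenable and with expectation. If $N$ is amenable, it implies that $A$ is amenable.

A unital completely positive map $\Phi:N_1\to N_2$, normal or not, can be applied entrywise to $N_1\ovt\bB(H)$. The resulting map $\Phi\otimes\id$ is $\bB(H)$-bimodular, so it sends $N_1\ovt N_3$ into $N_2\ovt N_3$ for every von Neumann algebra $N_3\subset\bB(H)$. In particular, relative amenability is stable under tensoring with $R_\infty$.

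\begin{lem}\label{lem:core}
Let $M=M_1\ast_BM_2$ and $A\subset eMe$. Let $\Phi:e\langle M,M_i\rangle e\to A$ be a conditional expectation whose restriction $E_A$ to $eMe$ is faithful and normal, and embed $\core(A)$ in $e\,\core(M)e$ by means of $E_A$. Then there are a von Neumann algebra $\cN\supset\core(M)$ containing a ping-pong projection for $\core(M)$, and a conditional expectation $e\cN e\to\core(A)$ extending $E_{\core(A)}$.
\end{lem}

\begin{proof}
Let $\cN$ be the crossed product of $\langle M,M_i\rangle$ by $\Ad\Delta_\varphi^{\mathrm it}$. The ping-pong projection in $\langle M,M_i\rangle$ is fixed by this action, so it is also one for $\core(M)$.

Let $\psi$ be a faithful normal state on $M$ with $e$ in its centralizer and $\psi=\psi\circ E_A$ on $eMe$. Then $\cN$ is also the crossed product by $\alpha_t=\Ad([D\psi:D\varphi]_t\Delta_\varphi^{\mathrm it})$, which extends $\sigma_t^\psi$. After averaging $\sigma^\psi_{-t}\circ\Phi\circ\alpha_t$ with an invariant mean on the discrete group $\R$, we may assume that $\Phi$ is equivariant. Its restriction to $eMe$ is unchanged. A crossed product by $\R$ is the fixed point algebra of the diagonal action on the tensor product with $\bB(\rL^2(\R))$ \cite[Chapter X]{Ta03}. So $\Phi\otimes\id$ restricts to the required expectation.
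\end{proof}

\section{The boundary algebra of a semifinite AFP von Neumann algebra}\label{sec:boundary}

From here to the end of Section \ref{sec:intermediate}, $\cM=\cM_1\ast_\cB\cM_2$ is a semifinite AFP and $q\in\cM$ is a finite trace projection. Put $\cM_0=\cM_\alg\cap\rL^2(\cM)$. A vector $\xi$ in a normal representation of $\cM$ is \emph{bounded} if $x\mapsto x\xi$ extends to a bounded operator $V_\xi$ on $\rL^2(\cM)$.

Let $\cL_0$ be the universal unital $\ast$-algebra generated by $\cM_\alg$ and a ping-pong projection $p$. Take the direct sum of all cyclic representations of $\cL_0$ whose restriction to $\cM_\alg$ extends normally to $\cM$. The \emph{boundary algebra} $\cL$ is the von Neumann algebra generated by $\cL_0$ in this representation. It contains $\cM$ as a unital von Neumann subalgebra. The boundary algebra of $\bM_n(\cM)=\bM_n(\cM_1)\ast_{\bM_n(\cB)}\bM_n(\cM_2)$ is $\bM_n(\cL)$.

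In any unital $\ast$-representation of $\cL_0$, call a vector \emph{normal} if its vector functional on $\cM_\alg$ extends to a normal functional on $\cM$.

\begin{lem}\label{lem:normal}
The normal vectors form a closed $\cL_0$-invariant subspace, on which the representation extends to a normal representation of $\cL$.
\end{lem}

\begin{proof}
The normal vectors form the largest closed $\cM_\alg$-invariant subspace on which the action of $\cM_\alg$ extends normally to $\cM$. We must show that $p$ preserves it. It has a dense set of bounded vectors $\xi$ such that $\xi=e\xi$ for some finite trace projection $e\in\cB$. For such $\xi$, for $x\in\cM_\alg$ and $y=exe$, identity \eqref{eq:cotlar} gives
$$\langle xp\xi,p\xi\rangle=\langle p\xi,h(y)^*\xi\rangle+\langle h'(y)\xi,p\xi\rangle-\langle hh'(y)\xi,\xi\rangle+\langle p\xi,E(y)^*\xi\rangle.$$
The modulus is at most $4\|V_\xi\|\,\|\xi\|\,\|exe\|_2$. So this functional has a density in $e\rL^2(\cM)e\subset\rL^1(\cM)$, and $p\xi$ is normal.
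\end{proof}

A functional $\phi$ is \emph{$Q$-central} if $\phi(aT)=\phi(Ta)$ for all $a\in Q$ and all $T$.

\begin{df}
A unital von Neumann subalgebra $Q\subset q\cM q$ is \emph{elementary} if there is a $Q$-central normal positive functional on $q\cL q$ that equals $\Tr$ on $q\cM q$.
\end{df}

\begin{lem}\label{lem:elementary}
Let $\cN\supset\cM$ be a von Neumann algebra containing a ping-pong projection. If there is a $Q$-central positive functional $\Omega$ on $q\cN q$, not necessarily normal, that equals $\Tr$ on $q\cM q$, then $Q$ is elementary.
\end{lem}

\begin{proof}
Extend $\Omega$ to $\cN$ by $\Omega(q\cdot q)$. Its GNS vector is normal. By Lemma \ref{lem:normal}, there is $\phi\in\cL_*^+$ that agrees with $\Omega$ on $\cL_0$. Both functionals equal $\Tr(q\,\cdot)$ on $\cM$. The Cauchy--Schwarz inequality and Kaplansky's density theorem then give $\phi(xTy)=\Omega(xTy)$ for all $x,y\in\cM$ and $T\in\cL_0$. Hence $\phi$ is $Q$-central.
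\end{proof}

\begin{prop}\label{prop:dichotomy}
Let $P\subset q\cM q$ be elementary, with $P\npreceq_\cM\cM_1$ and $P\npreceq_\cM\cM_2$. Then there is a conditional expectation $q\langle\cM,\cB\rangle q\to P$ that extends the trace preserving one on $q\cM q$.
\end{prop}

\begin{proof}
Let $\phi$ witness that $P$ is elementary, and put $H=\rL^2(\cL)$. The vector $\phi^{1/2}\in H$ commutes with $P$.

\emph{Step 1: removing the vertices.} Let $e_i\in\cL$ be the projection onto the orthogonal complement of $\cM_i(1-p_i)H$. It commutes with $\cM_i$, and $e_i\leq p_i$. The ping-pong relations give $e_ixe_i=E_{\cM_i}(x)e_i$ for $x\in\cM$. The closed span of $\cM e_iH$ is spanned by $e_iH$ and the spaces $we_iH$, where $w$ is a reduced word whose last letter is not in $\cM_i$. Each of these spaces lies in $p_1H$ or in $p_2H$. So the closed span is $z_iH$ for a central projection $z_i\in\cL$.

Take $a_k\in\cU(P)$ witnessing $P\npreceq_\cM\cM_i$. For $x,y\in\cM$ and $\alpha,\beta\in H$,
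$$|\langle a_kxe_i\alpha a_k^*,ye_i\beta\rangle|\leq\|E_{\cM_i}(y^*a_kx)e_i\alpha\|\,\|\beta\|\to0.$$
Hence $z_i\phi^{1/2}=0$. Put $z_\infty=1-z_1\vee z_2$ and replace $H$ by $z_\infty H$. Now $\cM_i^\circ(1-p_i)H$ spans a dense subspace of $p_iH$ for $i=1,2$.

\emph{Step 2: following a ray.} By induction, for every $n\geq1$ the space $H$ is spanned by the vectors $w\alpha$, where $w$ is a reduced word of length $n$ with last letter in some $\cM_j^\circ$ and $\alpha\in(1-p_j)H$. For two such vectors, $\langle w\alpha,w'\alpha'\rangle=\langle E(w'^*w)\alpha,\alpha'\rangle$. We obtain isometries
$$W_n:H\to\cF=\rL^2(\cM)\otimes_\cB H,\qquad W_n(w\alpha)=w\otimes\alpha,\qquad W_0\alpha=1\otimes\alpha.$$
They have orthogonal ranges and commute with the right action of $\cL$.

For $x\in\cM_j^\circ$, put $\ell(x)=p_jx(1-p_j)$ and $d(x)=p_jxp_j$ on $H$. Use the same notation on $\cF$, with $p_j$ replaced by the projection onto the words that begin in $\cM_j^\circ$. On both spaces $x=\ell(x)+d(x)+\ell(x^*)^*$. Directly from the definitions, with $W_{-1}=0$,
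\begin{equation}\label{eq:W}
\begin{gathered}
\ell(x)^*W_n=W_{n-1}\ell(x)^*\quad(n\geq0),\\
d(x)W_n=W_nd(x)\quad(n\geq1),\qquad d(x)W_0=0.
\end{gathered}
\end{equation}
On both spaces a reduced word $x=x_1\cdots x_m$ expands as $\sum_{i=0}^mL_i+\sum_{i=1}^mD_i$, where
\begin{align*}
L_i&=\ell(x_1)\cdots\ell(x_i)\,\ell(x_{i+1}^*)^*\cdots\ell(x_m^*)^*,\\
D_i&=\ell(x_1)\cdots\ell(x_{i-1})\,d(x_i)\,\ell(x_{i+1}^*)^*\cdots\ell(x_m^*)^*.
\end{align*}
On $H$ we have $L_i=0$ for $0<i<m$, because $(1-p_1)(1-p_2)=0$. By \eqref{eq:W}, the operator $W_k^*L_iW_l$ equals $L_i$ if $k-i=l-m+i\geq0$ and vanishes otherwise. Likewise $W_k^*D_iW_l$ equals $D_i$ if $k-i+1=l-m+i\geq1$ and vanishes otherwise.

For $0<t<1$, put $U_t=\sum_{n\geq0}t^nW_n$ and $U_t'=U_t-W_0$. Define a normal completely positive map
$$\Psi_t:\langle\cM,\cB\rangle\to\cL z_\infty,\qquad\Psi_t(Y)=(1-t)\bigl(U_t^*(Y\otimes1)U_t+t^{-1}U_t'^*(Y\otimes1)U_t'\bigr).$$
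It is unital and $\cB$-bimodular. In $\Psi_t(x)$, the coefficient of $L_0$ and $L_m$ and the coefficient of each $D_i$ are respectively
$$(1-t)\frac{t^m+t^{-1}t^{m+2}}{1-t^2}=t^m\qquad\text{and}\qquad(1-t)\frac{t^{m+1}+t^{-1}t^{m+1}}{1-t^2}=t^m.$$
Thus $\Psi_t(x)=t^mxz_\infty$.

Let $m_t$ be the contraction of $\rL^2(\cM)$ that multiplies words of length $m$ by $t^m$. By normality, $\Psi_t(x)\alpha=V_\alpha m_t(x)$ for all $x\in q\cM q$ and all bounded vectors $\alpha\in H$. So a point-$\sigma$-weak cluster point $\Psi$ of $\Psi_t$ as $t\to1$ satisfies $\Psi(x)=xz_\infty$ on $q\cM q$. Therefore $\phi\circ\Psi$ is a $P$-central positive functional on $q\langle\cM,\cB\rangle q$ that equals $\Tr$ on $q\cM q$. Such a functional defines the required conditional expectation, as in \cite[Theorem 2.1]{OP07}.
\end{proof}

\section{Central functionals on the boundary algebra}

\subsection{The Cotlar identity at infinity}
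The algebra $\cL_0$ acts on $\cM_0$ on the left, with $\cM_\alg$ acting by multiplication and $p\cdot x=h(x)$. It also acts on the right, by $x\cdot T=(T^*\cdot x^*)^*$, so that $x\cdot p=h'(x)$. The dot distinguishes these actions from products in $\cL$. The two actions commute only asymptotically.

Let $\cK_0$ be the span of the sequences $(yb_ky')_k$, where $y,y'\in\cM_\alg$ and $(b_k)$ is a norm bounded sequence in $\cB\cap\rL^2(\cB)$ with $\|b_k\|_2\to0$. Let $\cK$ be the space of $\|\cdot\|_2$-bounded sequences $(x_k)$ in $\cM_0$ such that $(E(yx_ky'))_k\in\cK_0$ for all $y,y'\in\cM_\alg$. Since $E$ preserves $\cK_0$, we have $\cK_0\subset\cK$.

\begin{lem}\label{lem:cotlar}
Both actions of $\cL_0$ preserve $\cK$ and $\cK_0$, and they commute on $\cK/\cK_0$. For all $(x_k)\in\cK$ and $S,T\in\cL_0$, the sequence
\begin{equation}\label{eq:defect}
Tx_kS-(T\cdot x_k)S-T(x_k\cdot S)+T\cdot(x_k\cdot S)
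\end{equation}
is bounded in $\cL$ and tends to $0$ strongly.
\end{lem}

\begin{proof}
Both spaces are self-adjoint $\cM_\alg$-bimodules. By \eqref{eq:commutator},
$$h(yb_ky')=h(y)b_ky'+\sum_jE(yb_kv_j)u_j,$$
so $h$ preserves $\cK_0$. For $x\in\cK$, \eqref{eq:commutator} also gives $h(xy')-h(x)y'\in\cK_0$. Hence, modulo $\cK_0$,
$$E(yh(x)y')\equiv E(yh(xy'))=E(h(y^*)^*xy')\equiv0,$$
so $h$ preserves $\cK$. Taking adjoints gives the same statements for $h'$. Since $h$ and $h'$ commute, the two actions commute on $\cK/\cK_0$.

Consider the $\cL_0$-bimodule of all sequences in $\cL$ modulo the bounded strongly null ones. Let $\iota$ be the natural map from $\cK/\cK_0$ into it, and put $\delta_T(x)=T\iota(x)-\iota(T\cdot x)$. We must show that each $\delta_T$ is right $\cL_0$-modular. We have $\delta_T=0$ for $T\in\cM_\alg$, and
$$\delta_{TT'}(x)=T\delta_{T'}(x)+\delta_T(T'\cdot x).$$
As the actions commute, it suffices to treat $T=p$. For the same reason $\delta_p$ is right $\cM_\alg$-modular. Finally, \eqref{eq:cotlar} gives $\delta_p(x)p-\delta_p(x\cdot p)=\iota(E(x))p=0$.
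\end{proof}

\subsection{A subalgebra has at most two ends}\label{sec:ends}
Fix a unital von Neumann subalgebra $C\subset q\cM q$, and put
$$D=C'\cap q\cM q,\qquad R=C'\cap q\cL q,\qquad H_C=\{\xi\in q\rL^2(\cL)q:c\xi=\xi c\text{ for all }c\in C\}.$$
We associate three projections with $C$.
\begin{itemize}
\item Let $z$ be the supremum of the left supports of the vectors in $H_C$. Since $H_C$ is an $R$-module, $z\in\cZ(R)$.
\item Let $q-g$ be the supremum of the left supports of all rows $v$ as in Theorem \ref{thm:intertwining}(3) that intertwine $C$ into $\cB$. Left multiplication by $D$ preserves the intertwining relation, so $g\in\cZ(D)$. A nonzero projection $f\in D$ satisfies $Cf\npreceq_\cM\cB$ if and only if $f\leq g$.
\item Let $s\in\cZ(D)g$ be the projection such that $D(g-s)$ is the kernel of the map $Dg\to R$, $d\mapsto dz$.
\end{itemize}

If $\chi$ is a self-adjoint $C$-central normal functional on $q\cL q$, the supports of $\chi_+$ and $\chi_-$ lie in $Rz$. So $\chi$ is determined by its restriction to $Rz$. Conversely, $Rz$ acts faithfully on $H_C$. Every normal positive functional on $Rz$ is thus a sum of vector functionals from $H_C$, and so it has a unique $C$-central normal extension to $q\cL q$. This extension is positive.

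The next theorem is the main step of the paper.

\begin{theo}\label{thm:ends}
The projection $gz$ is central in $R$. The algebra $Z=Rgz$ has a unique faithful normal finite trace $\kappa$ with the following two properties.
\begin{enumerate}
\item $\kappa(dz)=\Tr(ds)$ for all $d\in Dg$.
\item If $S,T\in Z$ are orthogonal to $Dgz$ with respect to $\kappa$, then $TS\in Dgz$.
\end{enumerate}
\end{theo}

Let $F_\kappa:Z\to Dgz$ be the $\kappa$-preserving conditional expectation. Property (2) says that $2F_\kappa-\id$ is a $\ast$-automorphism of $Z$. It follows that
\begin{equation}\label{eq:index}
\rho\leq2F_\kappa(\rho)\qquad\text{for all }\rho\in\rL^1(Z,\kappa)_+.
\end{equation}

\begin{proof}
We may assume that $g\neq0$. Fix a free ultrafilter $\omega$ on $\N$.

\emph{Step 1: a bimodule at infinity.} Choose $a_k\in\cU(C)$ with $\|E(xa_kgy)\|_2\to0$ for all $x,y\in\cM$. Choose $x_k\in\cM_0$ with $\|x_k\|\leq1$ and $\|x_k-a_kg\|_2\to0$. Then $(x_k)\in\cK$. In the Hilbert space ultrapower $\rL^2(\cM)_\omega$, put
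$$\zeta=(x_k)_\omega=(a_kg)_\omega,\qquad K=\overline{\operatorname{span}}\ \cL_0\cdot\zeta\cdot\cL_0.$$
By Lemma \ref{lem:cotlar}, the two actions commute on $K$. For both actions $\zeta$ is normal, with functional $\Tr(g\,\cdot)$. By Lemma \ref{lem:normal}, $K$ is a normal $\cL$-$\cL$-bimodule, and we drop the dots on $K$. By continuity, $y\zeta y'=(ya_kgy')_\omega$ for $y,y'\in\cM$. In particular, $\zeta$ commutes with $D$.

Let $\Lambda:K\to\rL^2(Dg)$ be the adjoint of the isometry $d\mapsto d\zeta$. For $T\in R$, put
$$F_+(T)=\Lambda(T\zeta),\qquad F_-(T)=\Lambda(\zeta T),\qquad F=\tfrac12(F_++F_-).$$
These are normal positive $D$-bimodular maps $R\to Dg$ that send $q$ to $g$.

For $y\in\rL^2(\cM)$, write $\ba y=(a_ky)_\omega$ and $y\ba=(ya_k)_\omega$. We claim that
\begin{equation}\label{eq:Lambda}
\langle w,\ba y\rangle=\langle w,y\ba\rangle=\langle\Lambda(w),y\rangle\qquad\text{for all }w\in K,\ y\in\rL^2(D).
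\end{equation}
This is clear for $y\in\rL^2(Dg)$. The elements $vv^*$, with $v$ as in the definition of $g$, span a $\sigma$-weakly dense ideal of $D(q-g)$. It therefore suffices to show that $\ba vv^*=(v\theta(a_k)v^*)_\omega$ is orthogonal to every $(w_k)\in\cK$. Up to an error that is uniformly small in $\|\cdot\|_2$, we may replace $v$ by a row $v'$ over $\cM_0$. Then
$$|\langle w_k,v'\theta(a_k)v'^*\rangle|\leq\|E(v'^*w_kv')\|_2\,\|\theta(q)\|_2\to0,$$
which proves the claim.

\emph{Step 2: a quadratic identity in $R$.} Let $\xi,\eta\in H_C$ be bounded, and let $S,T\in\cL_0$. Apply \eqref{eq:defect} to $\xi$ and take the inner product with $a_k\eta=\eta a_k$. For $w\in\cM_0$ we have
\begin{align*}
\langle wS\xi,a_k\eta\rangle&=\langle V_\eta^*S\xi,w^*a_k\rangle=\langle w,a_k(V_\eta^*S\xi)^*\rangle,\\
\langle Tw\xi,\eta a_k\rangle&=\langle wa_k^*\xi,T^*\eta\rangle=\langle w,(V_\xi^*T^*\eta)a_k\rangle,\\
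\langle w\xi,a_k\eta\rangle&=\langle w,a_kV_\xi^*\eta\rangle.
\end{align*}
Let $U$ be the weak limit along $\omega$ of the contractions $\alpha\mapsto a_kg\alpha a_k^*$ of $\rL^2(\cL)$. Since $x_k-a_kg\to0$ strongly, we obtain
\begin{equation}\label{eq:limit}
\langle US\xi,T^*\eta\rangle=\langle T\zeta,\ba(V_\eta^*S\xi)^*\rangle+\langle\zeta S,(V_\xi^*T^*\eta)\ba\rangle-\langle T\zeta S,\ba V_\xi^*\eta\rangle.
\end{equation}
Each term is separately $\sigma$-weakly continuous in $S$ and $T$. Hence \eqref{eq:limit} holds for all $S,T\in\cL$.

Now take $S,T\in R$. Then $S\xi$ and $T^*\eta$ lie in $H_C$, and $US\xi=gS\xi$. The operators $V_\xi$ and $V_\eta$ are $C$-bimodular, so their adjoints map $H_C$ into $\rL^2(D)$. By \eqref{eq:Lambda}, identity \eqref{eq:limit} becomes
$$\langle TgS\xi,\eta\rangle=\langle F_+(T)S\xi,\eta\rangle+\langle TF_-(S)\xi,\eta\rangle-\langle V_\xi\Lambda(T\zeta S),\eta\rangle.$$
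Replacing $a_k$ by $a_k^*$ exchanges $F_+$ and $F_-$. It also replaces $\Tr(\Lambda(T\zeta S))=\langle T\zeta S,\zeta\rangle$ by $\langle T\zeta^*S,\zeta^*\rangle=\langle S\zeta T,\zeta\rangle$.

The bounded vectors are dense in $H_C$, because the functional of a vector of $H_C$ on $q\cM q$ has its density in $\rL^1(D)$ and we can cut by spectral projections of that density. Averaging the identities for $a_k$ and $a_k^*$, we therefore find $\beta(T,S)\in\rL^2(Dg)$, left $D$-modular in $T$, such that
$$\bigl(TgS-F(T)S-TF(S)\bigr)\xi=-V_\xi\,\beta(T,S)$$
for all bounded $\xi\in H_C$, and
\begin{equation}\label{eq:symmetric}
\Tr(\beta(T,S))=\Tr(\beta(S,T)).
\end{equation}
Replace $\xi$ by $1_{[0,n]}(|\beta(T,S)|)\xi$ and let $n\to\infty$. Since $Rz$ acts faithfully on $H_C$, it follows that $s\beta(T,S)$ is bounded and that
\begin{equation}\label{eq:quadratic}
z\bigl(TgS-F(T)S-TF(S)\bigr)=-z\,s\beta(T,S)\in Dgz\qquad\text{for all }S,T\in R.
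\end{equation}

\emph{Step 3: existence.} Take $T\in(q-g)Rg$ and $S=T^*$. Then $F(T)=F(S)=0$, so $zTT^*\in Dgz$, which forces $zT=0$. Hence $gz$ is central in $R$. For $S,T\in gRg$, \eqref{eq:quadratic} gives
\begin{equation}\label{eq:product}
z(T-F(T))(S-F(S))\in Dgz.
\end{equation}

Put $m=F(g-gz)\in\cZ(D)g$. Let $g_0$ be its support and let $g_1=g-g_0$. With $T=g-gz$, \eqref{eq:product} shows that $mZ\subset Dgz$. Hence $g_0Z=Dg_0z$, and $g_0z$ is central in $Z$. On this summand define $\kappa$ by (1).

On the summand $g_1Z$, put $\kappa=\Tr\circ F$. Since $g_1m=0$, we have $F(g_1z)=g_1$. So $g_1\leq s$, property (1) holds, and
$$g_1Z=Dg_1z\oplus X,\qquad\text{where }X=g_1Z\cap\ker F.$$
The space $X$ is a self-adjoint $D$-bimodule, and $XX\subset Dg_1z$ by \eqref{eq:product}. So $d+x\mapsto d-x$ is a $\kappa$-preserving $\ast$-automorphism of $g_1Z$. As $\kappa$ is faithful on its fixed point algebra, $\kappa$ is faithful. For $S,T\in X$, we have $\beta(T,S)\in\rL^2(Dg_1)$, and \eqref{eq:quadratic} and \eqref{eq:symmetric} give
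$$\kappa(TS)=-\Tr(\beta(T,S))=\kappa(ST).$$
Since $\kappa$ is also $D$-central, it is a trace. It satisfies (2) because $X$ is the orthogonal complement of $Dgz$ in $Z$.

\emph{Step 4: uniqueness.} Let $\kappa'=\kappa(\rho\,\cdot)$ be another such trace, where $\rho$ is affiliated with the center of $Z$. By (1), $F_\kappa(\rho)=1$. By \eqref{eq:index}, $\rho=1+t$ with $t\in X$ self-adjoint and central. Since $F_\kappa((1+t)(t-t^2))=F_\kappa(t-t^3)=0$, the element $t-t^2$ is $\kappa'$-orthogonal to $Dgz$. Its square $t^2-2t^3+t^4$ thus lies in $Dgz$. Hence $t^3\in X\cap Dgz=\{0\}$, and $t=0$.
\end{proof}

Extend $\kappa$ by $0$ on $R(q-g)z$, and denote by $\kappa_C$ its $C$-central normal extension to $q\cL q$.

\begin{cor}\label{cor:kappa}
The functional $\kappa_C$ has the following properties.
\begin{enumerate}
\item It is $R$-central, and $\kappa_C\leq\Tr$ on $q\cM q$.
\item We have $\kappa_{uCu^*}=\kappa_C(u^*\cdot u)$ for $u\in\cU(q\cM q)$, and $\kappa_{Cf}=\kappa_C(f\cdot f)$ for every projection $f\in Dg$.
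\item If $\phi$ is a $C$-central normal positive functional on $q\cL q$ with $\phi\leq\Tr$ on $q\cM q$, then $g\phi^{1/2}=\rho^{1/2}\kappa_C^{1/2}$ for some $\rho\in Z$ with $0\leq\rho\leq2$.
\item If $C$ is abelian and $C_0\subset C$ is a unital subalgebra with $C_0\npreceq_\cM\cB$, then $\kappa_{C_0}=\kappa_C$, and this functional equals $\Tr$ on $q\cM q$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) For $u\in\cU(R)$, the $C$-central functionals $\kappa_C$ and $\kappa_C(u^*\cdot u)$ agree on $R$, so they are equal. The density of $\kappa_C$ on $q\cM q$ lies in $\rL^1(D)$, so it is $s$.

(2) Both statements follow from the uniqueness in Theorem \ref{thm:ends}. For the second one, note that the data $(D,R,z,g,s)$ of $Cf$ are $(fDf,fRf,fz,f,fs)$.

(3) Since $gz$ is central in $R$, the argument of (1) shows that $\phi$ commutes with $g$. Let $\rho\in\rL^1(Z,\kappa)_+$ be the density of $\phi|_Z$. Then $F_\kappa(\rho)\leq1$, so $\rho\leq2$ by \eqref{eq:index}. The $C$-central functionals $\phi(g\,\cdot)$ and $\kappa_C(\rho\,\cdot)$ agree on $R$ and hence coincide. Take square roots, using that $\rho$ commutes with $\kappa_C$.

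(4) Here $g=q$ for both algebras, and we can use the same $a_k\in\cU(C_0)$ in both constructions. Put $\chi(T)=\frac12\langle T\zeta+\zeta T,\zeta\rangle$ for $T\in q\cL q$. This functional equals $\Tr$ on $q\cM q$. It is $C$-central because $\zeta$ commutes with $C$. In both constructions, therefore, $\Tr(m)=\chi(q-z)=0$ and $\kappa=\Tr\circ F=\chi|_Z$. So $\kappa_{C_0}=\chi=\kappa_C$.
\end{proof}

\section{Proof of Theorem \ref{thmB}}

\subsection{The semifinite case}\label{sec:intermediate}

\begin{theo}\label{thm:semifinite}
Let $C\subset Q\subset P\subset q\cM q$ be unital von Neumann subalgebras. Assume that $C\npreceq_\cM\cB$, that $Q$ is elementary, and that $P\subset\cI(C,Q)$. Then $P$ is elementary.
\end{theo}

\begin{proof}
Let $\phi$ witness that $Q$ is elementary. The formula
$$\langle\Theta x,y\rangle=\langle x\phi^{1/2},\kappa_C^{1/2}y\rangle\qquad(x,y\in q\cM q)$$
defines a $C$-$Q$-bimodular contraction $\Theta$ of $\rL^2(q\cM q)$. It is positive, because $x\phi^{1/2}x^*$ and $\kappa_C^{1/2}$ lie in the positive cone of $\rL^2(\cL)$. We claim that
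\begin{equation}\label{eq:lower}
\langle\Theta x,x\rangle\geq2^{-1/2}\|x\|_2^2\qquad\text{for all }x\in\cI(C,Q).
\end{equation}

First let $v\in\bM_{1,n}(q\cM q)$ satisfy $cv=v\theta(c)$ for a normal $\ast$-homomorphism $\theta:C\to\bM_n(Q)$. Apply Section \ref{sec:ends} to
$$\widehat C=\{c\oplus\theta(c):c\in C\}\subset\bM_{1+n}(\cM),$$
using the nonnormalized trace on matrices. We mark the associated objects with hats and write $\widehat\kappa=\kappa_{\widehat C}$. Put
$$f=q\oplus0,\qquad V=\begin{pmatrix}0&v\\0&0\end{pmatrix},\qquad\xi=0\oplus\theta(q)(1_n\otimes\phi^{1/2}).$$
Then $f,V\in\widehat D$. Since $C\npreceq_\cM\cB$, we have $f\leq\widehat g$, and so $V=V\widehat g$. The vector $\xi$ is positive and commutes with $\widehat C$. Its functional on $\bM_{1+n}(\cM)$ is $\Tr((0\oplus\theta(q))\,\cdot)$. By Corollary \ref{cor:kappa},
$$f\widehat\kappa^{1/2}=\kappa_C^{1/2}\oplus0,\qquad\widehat g\xi=\rho^{1/2}\widehat\kappa^{1/2}\quad\text{with }0\leq\rho\leq2,$$
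and $\widehat\kappa$ is $\widehat R$-central. Since $\rho^{1/2}\geq2^{-1/2}\rho$, we get
\begin{align*}
\sum_j\langle\Theta v_j,v_j\rangle&=\langle V\xi,\widehat\kappa^{1/2}V\rangle=\widehat\kappa(V^*V\rho^{1/2})\\
&\geq2^{-1/2}\,\widehat\kappa(V^*V\rho)=2^{-1/2}\|V\xi\|^2=2^{-1/2}\sum_j\|v_j\|_2^2.
\end{align*}
The same inequality holds for intertwining rows $v$ with entries in $\rL^2(q\cM q)$, by approximating $v$ with $1_{[0,k]}(vv^*)v$.

If \eqref{eq:lower} failed, the compression of $\Theta$ to $\cI(C,Q)$ would have a nonzero spectral subspace for some interval $[0,t]$ with $t<2^{-1/2}$. This subspace is a $C$-$Q$-subbimodule. By Section \ref{sec:QN}, it contains the entries of a nonzero intertwining row, which contradicts the inequality above. This proves the claim.

Let $e\in P'\cap q\cM q$ be a nonzero projection. It commutes with $C$, so $eu\in\cI(C,Q)$ for every $u\in\cU(P)$. By \eqref{eq:lower},
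$$\langle eu\phi^{1/2}u^*e,\kappa_C^{1/2}\rangle\geq2^{-1/2}\Tr(e).$$
Let $\eta$ be the element of minimal norm in the closed convex hull of $\{u\phi^{1/2}u^*:u\in\cU(P)\}$. It commutes with $P$, and $e\eta\neq0$ for every $e$ as above. So the density $\gamma\in\rL^1(P'\cap q\cM q)$ of its functional on $q\cM q$ has support $q$. The vectors $\gamma^{-1/2}1_{[1/k,\infty)}(\gamma)\eta$ then converge in norm to a vector that commutes with $P$ and whose functional equals $\Tr$ on $q\cM q$.
\end{proof}

For tracial $M$, Theorem \ref{thmB} already follows from Lemma \ref{lem:elementary}, Theorem \ref{thm:semifinite} with $C=Q=A$, and Proposition \ref{prop:dichotomy}.

\subsection{Reduction to the semifinite case}
In general we need a finite subalgebra $C$ that witnesses $A\npreceq_MB$. We use the following result of Marrakchi \cite[Theorems D(6) and E(3)]{Ma23}. Let $N_0\subset N$ be an inclusion with expectation and with separable predual, where $N_0$ is a tensor product of two von Neumann algebras of type ${\rm III_1}$. Then there is a maximal abelian subalgebra $C\subset N_0$ with expectation such that
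\begin{equation}\label{eq:marrakchi}
C'\cap\core(N)=\core(C)\vee(N_0'\cap\core(N)).
\end{equation}
In the rest of this section, a tilde denotes the tensor product with $R_\infty$.

\begin{lem}\label{lem:abelian}
Let $A\subset eMe$ and $B\subset M$ be with expectation, with $A\npreceq_MB$. Then there is an abelian subalgebra $C\subset\widetilde A$ with expectation such that $C\npreceq_{\widetilde M}\widetilde B$.
\end{lem}

\begin{proof}
Put $N=M\ast_B(B\ovt\rL(\Z))$, and let $u$ be the canonical generator of $\rL(\Z)$. Let $\pi:\langle M,B\rangle\to\langle N,M\rangle$ be as in \eqref{eq:pi}. If $x\in A'\cap eNe$ and $E_M(x)=0$, then
$$Y\mapsto E_A(e_Mx^*\pi(Y)xe_M)$$
is a normal $A$-bimodular completely positive map $\langle M,B\rangle\to A$, where we identify $e_M\langle N,M\rangle e_M$ with $M$. It sends $e$ to $E_A(E_M(x^*x))$. Theorem \ref{thm:intertwining}(1) gives $x=0$. Thus $A'\cap eNe\subset M$.

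The core $\core(\widetilde N)$ embeds in $\core(N)\ovt\core(R_\infty)$, and its dual action is the restriction of the dual action on the second factor. Since $R_\infty'\cap\core(R_\infty)=\C$ by \cite{CT77}, an element of $\core(\widetilde N)$ that commutes with $R_\infty$ is fixed by the dual action, and so it lies in $N$. Hence $\widetilde A'\cap\core(e\widetilde Ne)=A'\cap eNe\subset M$.

As $\widetilde A\cong\widetilde A\ovt R_\infty$, we can apply \eqref{eq:marrakchi} to $\widetilde A\subset e\widetilde Ne$. We obtain an abelian $C\subset\widetilde A$ with expectation such that
$$C'\cap e\widetilde Ne\subset\core(\widetilde M)\cap\widetilde N=\widetilde M.$$
Suppose that a partial isometry $v$ witnesses $C\preceq_{\widetilde M}\widetilde B$. Then $y=vuv^*$ commutes with $C$, and $E_{\widetilde M}(y)=0$. So $y=0$. But $E_{\widetilde M}(y^*y)=vE_{\widetilde B}(v^*v)v^*\neq0$, a contradiction.
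\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Assume that (1) and (2) fail, and put $e=1_A$. Let $E_A$ be the expectation provided by relative amenability. It factors through an expectation $E_P$. These expectations give inclusions
$$\core(\widetilde A)\subset\core(\widetilde P)\subset e\cM e,\qquad\text{where }\cM=\core(\widetilde M)=\core(\widetilde M_1)\ast_\cB\core(\widetilde M_2),\quad\cB=\core(\widetilde B).$$

Take $C\subset\widetilde A$ as in Lemma \ref{lem:abelian}. Choose a faithful normal state $\psi$ on $e\widetilde Me$ with $\psi=\psi\circ E_C\circ E_{\widetilde A}$, and let $\lambda(t)\in\core(\widetilde A)$ be the unitaries that implement $\sigma^\psi$. They commute with $C$. The algebra they generate contains finite trace projections increasing to $e$. Let $q$ be one of them. We check the hypotheses of Theorem \ref{thm:semifinite} for
$$Cq\subset q\,\core(\widetilde A)q\subset q\,\core(\widetilde P)q.$$

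First, $Cq\npreceq_\cM\cB$. Indeed, take $a_k\in\cU(C)$ as in Theorem \ref{thm:intertwining}(2). Then $E_\cB(xa_ky)\to0$ strongly for all $x,y$ in the algebraic crossed product associated with a state preserved by $E_{\widetilde B}$. By Kaplansky's density theorem, $\|E_\cB(xa_kqy)\|_2\to0$ for all $x,y\in\cM$, exactly as in \cite[Proposition 2.10]{BHR12}.

Second, $q\,\core(\widetilde A)q$ is elementary, by Lemmas \ref{lem:core} and \ref{lem:elementary}.

Third, let $X=(x_j)$ be an $\widetilde A$-intertwining row. The operator $\sum_jx_je_{\core(\widetilde A)}x_j^*$ in $\langle e\cM e,\core(\widetilde A)\rangle$ commutes with $\widetilde A$. Its compression by $q$ commutes with $Cq$ and has finite canonical trace $\Tr(qXX^*q)$. The spectral subspaces of this compression for the intervals $[\varepsilon,\infty)$, $\varepsilon>0$, are thus $Cq$-$\core(\widetilde A)$-bimodules of finite dimension over $\core(\widetilde A)$. Multiplying them by $q$ on the right, we see that
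$$qx_j\lambda(t)q\in\cI\bigl(Cq,q\,\core(\widetilde A)q\bigr)\qquad\text{for all }j\text{ and }t.$$
For $x\in\QN_M(A)$ and $u\in\cU(R_\infty)$, the element $x\otimes u$ is an entry of such a row. Hence $q\,\core(\widetilde P)q\subset\cI(Cq,q\,\core(\widetilde A)q)$.

By Theorem \ref{thm:semifinite}, $q\,\core(\widetilde P)q$ is elementary. By Theorem \ref{thm:intertwining}(4), it embeds into neither $\core(\widetilde M_1)$ nor $\core(\widetilde M_2)$. Proposition \ref{prop:dichotomy} gives a conditional expectation $\Phi_q:q\langle\cM,\cB\rangle q\to q\,\core(\widetilde P)q$ that extends the trace preserving one. As $q$ increases to $e$, a cluster point of the maps $\Phi_q(q\cdot q)$ is a conditional expectation
$$e\langle\cM,\cB\rangle e\to\core(\widetilde P)$$
that extends $E_{\core(\widetilde P)}$. We restrict it to $e\langle M,B\rangle e$, using the canonical identification $\langle\cM,\cB\rangle=\core(\langle\widetilde M,\widetilde B\rangle)$ from \cite[Section 2]{Is19}. We then compose with conditional expectations $\core(\widetilde P)\to\widetilde P\to P$, the first of which is obtained by averaging over the dual action. The result is a conditional expectation $e\langle M,B\rangle e\to P$ that extends $E_P$. So (3) holds.
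\end{proof}

\section{Proofs of Theorems \ref{thmA} and \ref{thmC}}

It remains to understand when $M\preceq_MM_i$. The following argument is adapted from \cite[Section 3]{BH16}.

\begin{prop}\label{prop:corner}
Let $M=M_1\ast_BM_2$ with $B$ amenable. Let $z_0\in\cZ(M)$ be a projection such that $Mz_0$ has no amenable direct summand and $Mz_0\preceq_MM_1$. Let $r\in\cZ(M_1)$ be the largest projection such that $M_1r$ has no amenable direct summand. Then there is a projection $z\in\cZ(M)z_0$ such that $rz\neq0$ and $zrxr=0$ for all $x\in\ker E_{M_1}$. In particular, $M_1\subset M$ has a trivial corner.
\end{prop}

\begin{proof}
Theorem \ref{thm:intertwining}(1) gives a nonzero normal $M$-bimodular completely positive map $\Phi:\langle M,M_1\rangle\to Mz_0$. After multiplying by a central element, we may assume that $z=\Phi(1)$ is a nonzero central projection.

Suppose that $rz=0$. Then $z=JzJ\leq J(1-r)J$, so $z\langle M,M_1\rangle z$ is amenable. Since $\Phi$ restricts to a conditional expectation from this algebra onto $Mz$, we get a contradiction. So $rz\neq0$.

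Since $B$ is amenable, $M_1r\npreceq_{M_1}B$. With $\pi$ and $p_1,p_2$ as in \eqref{eq:pi}, the map $Y\mapsto rE_{M_1}(\Phi(\pi(Y)))r$ therefore vanishes, by Theorem \ref{thm:intertwining}(1). Hence $\Phi(rp_2r)=0$. For $w\in\cW_{22}$, we have $p_1wp_1=0$, so
$$rwr=rp_2wr+rp_1wp_2r.$$
The Cauchy--Schwarz inequality gives $zrwr=\Phi(rwr)=0$. Finally, $r$ commutes with $M_1$, and $M_1\cW_{22}M_1$ spans a $\sigma$-weakly dense subspace of $\ker E_{M_1}$. So $zrxr=0$ on $\ker E_{M_1}$, and $(rz)M(rz)=M_1rz$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Apply Theorem \ref{thmB} with $P=M$. Alternative (3) would make $M$ amenable, and Proposition \ref{prop:corner} excludes (2). Hence $A\preceq_MB$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By \cite[Theorem 4.1]{Ue10}, there is a projection $z_0\in\cZ(M)$ such that $Mz_0$ is a nonamenable factor and $M(1-z_0)$ is finite dimensional. Every diffuse subalgebra of $M$ lies in $Mz_0$.

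We first show that $Mz_0\npreceq_MM_1$. Otherwise Proposition \ref{prop:corner} applies. Here $z=z_0$, and $r\leq z_0$ because $M_1r$ is diffuse. So $r\neq0$ and $ryr=0$ for all $y\in M_2^\circ$. But freeness gives $\varphi(y^*ryr)=\varphi(r)^2\varphi(y^*y)$, which is nonzero for $y\neq0$. By symmetry, $Mz_0\npreceq_MM_2$ as well.

Now let $A\subset eMe$ be diffuse, amenable, quasi-regular and with expectation. Then $e\leq z_0$ and $A\npreceq_M\C$. The algebra $P=eMe$ is nonamenable and embeds into neither $M_1$ nor $M_2$. This contradicts Theorem \ref{thmB}.
\end{proof}

\section{Proof of Theorem \ref{thmD} and a counterexample}

\begin{proof}[Proof of Theorem \ref{thmD}]
Take $\cM=M$ and $q=1$. Let $A\subset M$ be a unital type I subalgebra with $A\npreceq_MB$. By \cite{Ka84}, every maximal abelian subalgebra $C\subset A$ is unitarily conjugate in $A$ to a fixed diagonal subalgebra. So $C$ is regular in $A$, and it contains a partition of unity by projections $f$ with $fAf=Cf$. The latter property gives $C\npreceq_MB$.

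By Corollary \ref{cor:kappa}(2), $\kappa_C$ is invariant under the normalizer of $C$, and so it is $A$-central. Consequently $\kappa_C$ does not depend on the choice of $C$. Denote it by $\mu_A$. By Corollary \ref{cor:kappa}(2) and (4), $\mu_A$ is invariant under the normalizer of $A$ and restricts to the trace on $M$.

A unital subalgebra $A_0\subset A$ is again of type I. Suppose that $A_0\npreceq_MB$, and extend a maximal abelian subalgebra of $A_0$ to one of $A$. Corollary \ref{cor:kappa}(4) then gives $\mu_{A_0}=\mu_A$. Hence
$$\mu_{A_n}=\mu_{A_n\cap A_{n+1}}=\mu_{A_{n+1}}\qquad\text{for all }n.$$
This common functional is $P$-central. So $P$ is elementary, and Proposition \ref{prop:dichotomy} applies.
\end{proof}

Suppose now that a nonamenable tracial free product $M$ is generated by Haar unitaries $u_1,u_2,\dots$ with $u_nu_{n+1}=u_{n+1}u_n$. Then $M$ is diffuse, and Theorem \ref{thmD} with $A_n=\{u_n,u_{n+1}\}''$ gives $M\preceq_MM_i$ for some $i$. The proof of Theorem \ref{thmA} shows that this is impossible.

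\begin{example}\label{ex:SL2}
The action on the tree of $\SL_2(\mathbf Q_2)$ gives a splitting \cite[II.1.4]{Se80}
$$\Gamma=\SL_2(\Z[1/2])=\SL_2(\Z)\ast_{\Gamma_0(2)}\SL_2(\Z).$$
Write $M=\rL(\Gamma)=M_1\ast_BM_2$ accordingly. Let $A_1$ and $A_2$ be the algebras of the subgroups of upper triangular matrices and of monomial matrices. Then $A_1$ is amenable, $A_2$ is of type I, and together they generate $M$. Their intersection contains the group element $\operatorname{diag}(2,1/2)$, which acts hyperbolically on the tree. So $A_1\cap A_2\npreceq_MB$.

On the other hand, $M\npreceq_MM_i$, because the vertex groups have infinite index. Moreover, $M$ is not amenable relative to $B$. Indeed, $\Gamma$ is dense in the nonamenable group $\SL_2(\mathbf Q_2)$ and $\Gamma_0(2)$ is its intersection with a compact open subgroup, so $\Gamma_0(2)$ is not co-amenable in $\Gamma$. Thus Theorem \ref{thmD} fails if one of the subalgebras is only assumed to be amenable.
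\end{example}

\end{document}
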